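\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Def}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\diam}{\operatorname{diam}}

\title{Thermodynamic Limit of Charged Crystal Defects with the Many-Electron Coulomb Hamiltonian at High Temperature}
\author{Claude}
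\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study localised, possibly charged, defects in a crystal of point nuclei. The electrons are governed by the many-body Schr\"odinger Hamiltonian with the full Coulomb interaction, in the canonical ensemble on a periodic supercell. At all sufficiently high temperatures we prove that the Fermi level, the defect formation free energy and all positional correlation functions converge as the supercell grows. The limiting Fermi level is that of the perfect crystal. Every defect is perfectly screened, and its influence at distance $r$ is $O(r^{-6+\epsilon})$, where $6$ is the exponent predicted for quantum plasmas. The results include the homogeneous electron gas.
\end{abstract}

\section{Introduction}

The properties of a crystal defect are computed in a finite cell with a chosen number of electrons. They are meaningful if they converge as the cell grows and if the limit does not depend on that choice. For a charged defect both requirements rest on screening of the Coulomb interaction.

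Chen, Lu and Ortner \cite{CLO} settled this question for non-interacting tight binding models at positive temperature. They showed that the limit is described by a grand potential at the Fermi level of the host. They asked whether this remains true for more accurate models, and named the Coulomb interaction and charged defects as the main obstacles.

The known results in that direction concern one-particle and mean-field theories. Tight binding insulators and self-consistent models with short-range interaction are treated in \cite{OT,Thomas}. Locality and neutrality of defects in Thomas--Fermi--von Weizs\"acker theory are proved in \cite{CLL,CE,NO}. For the reduced Hartree--Fock model, defects in insulators are constructed in \cite{CDL}. At positive temperature, small defects in that model are totally screened \cite{Levitt} and its force constants decay exponentially \cite{CLT}. A survey is given in \cite{GLO}.

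For the many-body Coulomb Hamiltonian the free energy per volume has a limit \cite{LL,LN,Fef,HLS}. A defect is an effect of order one and is invisible at that precision. Convergence of correlation functions and Debye screening are known for \emph{classical} Coulomb gases at high temperature \cite{Br,BF,Imb}. In the quantum case, limits of correlation functions were constructed for charge-symmetric systems without Fermi statistics \cite{FP}. The review \cite[\S I.C]{BM} records no other result on the existence of these limits, and we know of none for continuum fermions. The quantum problem differs in kind, because exponential screening is expected to fail at every temperature \cite{BF2,BS,BKe}. Formal expansions predict that two static charges interact like $r^{-6}$ \cite{AM,CM,BM}.

We answer the question of \cite{CLO} for the many-body Hamiltonian itself, at high temperature. The nuclei are points, the electrons are fermions with spin, and the interaction is not modified at short or long distances. Theorems~\ref{thm:mu} and \ref{thm:main} give the thermodynamic limit. Theorem~\ref{thm:loc} gives perfect screening and locality with every exponent below the predicted one.

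The proof starts from Ginibre's loop representation \cite{Gin} and the sine-Gordon transformation. The electrostatic field splits into its average over imaginary time and a remainder. The average is screened, and we integrate it by a contour expansion in the manner of \cite{Br,BF,Imb}. The remainder is not screened and behaves like the field of a dipole gas; this picture is due to \cite{BF2,AM,BKe}. We integrate it by a renormalisation group modelled on those for classical dipoles \cite{GK,BY}. What has to be added is a way to join the two constructions for complex weights and infinitely many field components. We write the remainder as a vector potential, which couples to the electrons through a stochastic integral. It then perturbs the static problem by a small amount of quadratic growth, uniformly in the static field. Invariance under shifts of imaginary time removes all linear terms, and this is the source of the exponent $6$.

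\subsubsection*{Outline}
Section~\ref{sec:model} introduces the finite system and Section~\ref{sec:results} states the results. Section~\ref{sec:concl} discusses their scope. The proofs are in Section~\ref{sec:proofs}.

\subsubsection*{Notation}
We use atomic units and write $\beta$ for the inverse temperature. The pairing $(f,g)=\int fg$ is bilinear. The constants $C,c>0$ may change from line to line and never depend on the size of the cell.

\section{The Many-Electron Model}\label{sec:model}

\subsection{Free energy}
For $L\in\mathbb N$ let $\Lambda_L=\R^3/L\Z^3$. Let $G_L$ be the solution of $-\Delta G_L=4\pi(\delta_0-L^{-3})$ with mean zero. A configuration of nuclei is a finite sum $\n$ of point charges in $\Lambda_L$. Its repulsion energy $I_L(\n)$ is the sum of $\n(\{y\})\n(\{y'\})G_L(y-y')$ over unordered pairs of distinct points. On $\bigwedge^N L^2(\Lambda_L;\mathbb C^2)$ we consider
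\[
H_L(\n,N)=\sum_{i=1}^N\Big(-\tfrac12\Delta_{x_i}-G_L*\n(x_i)\Big)+\sum_{i<j}G_L(x_i-x_j)+I_L(\n).
\]
As usual in supercell calculations, the use of $G_L$ compensates any net charge by a uniform background.

We fix a $\Z^3$-periodic host $\n_0$ with finitely many nuclei per unit cell. For a perturbation $\nu$ of the host we set
\[
Z_L(\nu,N;f)=\operatorname{Tr}\Big[\prod_{i=1}^N\big(1+f(x_i)\big)\,e^{-\beta H_L(\n_0+\nu,N)}\Big].
\]
The canonical free energy is $F_L(\nu,N)=-\beta^{-1}\log Z_L(\nu,N;0)$.

\subsection{Other quantities of interest}
The chemical potential is $\mu_L(\nu,N)=F_L(\nu,N+1)-F_L(\nu,N)$. The correlation measures $\rho^{(n)}_{L,\nu,N}$ are the symmetric positive measures on $\Lambda_L^n$ given by
\[
\frac{Z_L(\nu,N;f)}{Z_L(\nu,N;0)}=1+\sum_{n\ge1}\frac1{n!}\int f^{\otimes n}\,d\rho^{(n)}_{L,\nu,N}.
\]
In particular $\rho^{(1)}$ is the electron density.

\section{Thermodynamic limit of a crystal defect}\label{sec:results}

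\subsection{Reference configuration}
Fix an electron density $\rho>0$. A neutral crystal has $\rho=\n_0([0,1)^3)$, and $\n_0=0$ gives the homogeneous electron gas. Fix also $Z_*,r_*>0$ and $\epsilon\in(0,1)$. The class $\Def(x)$ of \emph{defects at $x$} consists of the measures
\[
\nu=\sum_kZ_k\delta_{y_k},\qquad Z_k\in\Z,\quad\sum_k|Z_k|\le Z_*,\quad|y_k-x|\le r_*.
\]
The charge of $\nu$ is $Q(\nu)=\sum_kZ_k$. Negative $Z_k$ remove nuclei, so vacancies, interstitials, substitutions and displacements are all included.

There is $\beta_0>0$, depending only on $\n_0,\rho,Z_*,r_*,\epsilon$, such that the results below hold for every $0<\beta<\beta_0$. Throughout, $N_L$ is any sequence of integers with $N_L/L^3\to\rho$.

\subsection{Limit of the chemical potential}
\begin{theorem}\label{thm:mu}
There is $\mu_\#\in\R$, independent of the defect and of the sequence $N_L$, such that $\mu_L(\nu,N_L)\to\mu_\#$ for every $\nu\in\Def(x)$.
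\end{theorem}

\subsection{Main result: the thermodynamic limit}
\begin{theorem}\label{thm:main}
For every $\nu\in\Def(x)$ there are a number $\G(\nu)$ and measures $\rho_\nu^{(n)}$ on $\R^{3n}$, independent of the sequence $N_L$, such that
\begin{equation}\label{eq:main}
F_L(\nu,N_L+q)-F_L(0,N_L)\longrightarrow\G(\nu)+\mu_\#\,q\qquad\text{for all }q\in\Z,
\end{equation}
and $\rho^{(n)}_{L,\nu,N_L}\to\rho^{(n)}_\nu$ vaguely for all $n\ge1$.
\end{theorem}

Thus $\G$ is the grand potential of the defect at the Fermi level of the host. The next theorem takes the place of the exponential locality of tight binding models.

\begin{theorem}\label{thm:loc}
Let $\nu\in\Def(0)$.
\begin{enumerate}
\item[(i)] If $\nu'\in\Def(x)$ and $|x|\ge2r_*+1$, then \eqref{eq:main} also holds for $\nu+\nu'$, and
\[
|\G(\nu+\nu')-\G(\nu)-\G(\nu')|\le C|x|^{-6+\epsilon}.
\]
\item[(ii)] If $f$ is continuous and supported in the ball of radius $r$ about $x$, then
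\[
\Big|\int f^{\otimes n}\,d\big(\rho^{(n)}_\nu-\rho^{(n)}_0\big)\Big|\le C_{n,r}\|f\|_\infty^n(1+|x|)^{-6+\epsilon}.
\]
\item[(iii)] The measure $\rho^{(1)}_\nu-\rho^{(1)}_0$ has finite total variation, and its total mass is $Q(\nu)$.
\end{enumerate}
The constants may depend on $\beta$, but not on $\nu,\nu',x,f$.
\end{theorem}

\subsection{Equilibration of nuclei}
Let $\nu_y=\nu_0+\sum_{k=1}^nZ_k\delta_{y_k}\in\Def(0)$, where $\nu_0$ and the charges $Z_k$ are fixed. Let $y=(y_1,\dots,y_n)$ range over a compact set $\mathcal Y$ on which the $y_k$ are distinct from each other and from the nuclei of $\n_0+\nu_0$.

\begin{corollary}\label{cor}
The convergence \eqref{eq:main} is uniform in $y\in\mathcal Y$. Every accumulation point of minimisers of $F_L(\nu_y,N_L)$ over $\mathcal Y$ minimises $\G(\nu_y)$. Every strict local minimiser of $\G(\nu_y)$ is a limit of local minimisers of $F_L(\nu_y,N_L)$.
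\end{corollary}

\begin{remark}
The only hypothesis is that $\beta$ is small. No stability of the electronic state is assumed. The electron number may differ from neutrality by $o(L^3)$, whereas \cite{CLO} requires a bounded difference.
\end{remark}

\section{Conclusions}\label{sec:concl}
At high temperature, the description of defects found in \cite{CLO} holds for interacting electrons and charged defects. A defect does not move the Fermi level and carries no net charge, and its formation free energy is well defined.

The result has limits. The electrons are non-degenerate, as in the Debye--H\"uckel regime of \cite{BF,Imb}, so nothing is said about solids at room temperature. Only finitely many nuclei are relaxed, and we give no rate of convergence in $L$. Theorem~\ref{thm:loc} is an upper bound. We do not prove the matching lower bound predicted in \cite{AM,CM}. For the density itself a faster decay is predicted.

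\section{Proofs}\label{sec:proofs}

The constants are chosen in this order: $A_0=2^{200}$, a small $\delta$, a large integer $R$, a small $g$, a small $\beta$, and finally a large $L$. In \S\S\ref{sec:tools}--\ref{sec:rg} the constants $C,c$ do not depend on $\delta,R,g,\beta$ unless this is displayed. The symbol $o(1)$ denotes a quantity whose $\limsup_{L\to\infty}$ tends to zero as $\beta\to0$, uniformly in the defects and the fields. We fix integers $M=M_L$ with $M/L^3\to\rho$.

We measure lengths in units of $\ell=\lfloor\delta(4\pi\beta\rho)^{-1/2}\rfloor$. The cell becomes a torus $T$ of side $\LL=L/\ell$. In $\beta H_L$ the kinetic energy becomes $-\frac12\lambda^2\Delta$ and the pair potential becomes $hG$, where $-\Delta G=\delta_0-|T|^{-1}$ and
\begin{equation}\label{eq:scales}
h=4\pi\beta/\ell\asymp\beta^{3/2},\qquad\lambda=\sqrt\beta/\ell\asymp\beta,\qquad 1/\ell\asymp\beta^{1/2}.
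\end{equation}
The host potential becomes a function $W$ of period $1/\ell$.

\subsection{Polymer estimates}\label{sec:tools}

\paragraph{Blocks and polymers.}
Let $T_j$ be the torus of side $\LL_j=\LL/R^j\ge100$. Cut each coordinate circle at the integers in $[1-\LL_j/2,\LL_j/2-1]$. This gives unit intervals and one \emph{seam} interval of length in $[2,4)$. \emph{Blocks} are products of these closed intervals. After dilation by $R$, an interval of $T_{j+1}$ is a union of between $R$ and $4R$ intervals of $T_j$.

Two blocks are adjacent if they intersect, and $d$ is the resulting graph distance. A \emph{polymer} $X$ is a nonempty set of blocks, not necessarily connected. We write $|X|$ for its cardinality and $X^+$ for $X$ together with all adjacent blocks. Polymers are \emph{disjoint} if they have no common block. Put
\[
\Gamma_A(X)=A^{|X|}\min_{\mathcal T}\prod_{BB'\in\mathcal T}d(B,B')^7,\qquad
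\|a\|_A=\sup_B\sum_{X\ni B}\Gamma_A(X)|a(X)|,
\]
where $\mathcal T$ runs over trees with vertex set $X$. Then
\[
\Gamma_A(X\cup Y)\le\Gamma_A(X)\Gamma_A(Y)(1+d(X,Y))^7,\quad
\Gamma_A(X^+)\le\Gamma_{A^{27}}(X),\quad
\Gamma_2(X)\ge c(1+\diam X)^7.
\]

\begin{lemma}\label{lem:tree}
Let $a\ge0$. Let $J\ge0$ be a symmetric function of two blocks, with $J_*=\sup_B\sum_{B'}J(B,B')(1+d(B,B'))^7$. Define
\[
b_n(Y)=\frac1{n!}\sum_{X_1\cup\dots\cup X_n=Y}\ \prod_ia(X_i)\sum_{\mathcal T}\sum_{(B_{ij})}\ \prod_{ij\in\mathcal T}J(B_{ij},B_{ji})\prod_{i,B}d_{i,B}!\,.
\]
Here $\mathcal T$ is a tree on $\{1,\dots,n\}$, the block $B_{ij}\in X_i$ is an end of the edge $ij$, and $d_{i,B}=\#\{j:B_{ij}=B\}$. Then $\|b_n\|_A\le C^nJ_*^{n-1}\|a\|_{2A}^n$. The same holds if the blocks of the $X_i$ are counted with multiplicities.
\end{lemma}
\begin{proof}
Root the tree at a polymer containing the given block, which costs a factor $n$, and sum from the leaves. If $i$ has degree $d_i$, the sum of $\prod_Bd_{i,B}!$ over the ends in $X_i$ is
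\[
d_i!\binom{d_i+|X_i|-1}{d_i}\le d_i!\,2^{d_i+|X_i|}.
\]
Each edge then gives $J_*$ and each vertex gives $\|a\|_{2A}$. Cayley's formula gives $\sum_{\mathcal T}\prod_id_i!\le C^nn!$.
\end{proof}

With $J=1_{B=B'}$, the lemma bounds sums over families of polymers that are connected by overlap. It also bounds Mayer series, by Penrose's inequality \cite{Pen}: for $v_{ij}\in[0,\infty]$, the sum of $\prod(e^{-v_{ij}}-1)$ over connected graphs has modulus at most $\sum_{\mathcal T}\prod_{ij\in\mathcal T}(1-e^{-v_{ij}})$.

\paragraph{Stars.}
Suppose that $|U(X)|\le w(X)\sum_{B\in X}E_B$ with $E_B\ge0$. Expand $\exp\sum_XU(X)$ in powers of the $U(X)$, insert this bound, and collect the factors that carry the same $E_B$. The terms are then dominated by products of \emph{stars} $(B;X_1,\dots,X_r)$, with $r\ge1$, $X_i\ni B$, and at most one star for each $B$. A star has support $\bigcup_iX_i$ and weight
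\begin{equation}\label{eq:star}
\frac{E_B^r}{r!}\prod_{i=1}^rw(X_i).
\end{equation}
This regrouping preserves connectedness by overlap. The sum of $\prod_iw(X_i)$ over stars with $r$ rays, as a function of the support, has $\|\cdot\|_A$-norm at most $r\|w\|_{2A}^r$.

\begin{lemma}\label{lem:geo}
For a polymer $X$ of $T_j$, let $\bar X$ be the set of blocks of $T_{j+1}$ whose dilations contain a block of $X$. If $R\ge R(A)$, then $\Gamma_A(\bar X)\le C_A2^{-|X|}\Gamma_4(X)$. If moreover $\diam X\ge R$, then $\Gamma_A(\bar X)\le C_AR^{-3}\Gamma_4(X)$.
\end{lemma}
\begin{proof}
Take an optimal tree on $X$, and suppose that $k$ of its edges are longer than $\sqrt R$. Remove them. A remaining component with $n$ vertices is covered by a walk of length at most $2n\sqrt R$. Hence $|\bar X|\le C(1+k+|X|/\sqrt R)$. An edge of length $d$ is mapped to one of length at most $\lceil d/R\rceil$. This is at most $d$, and at most $2d/\sqrt R$ for the long edges. Therefore
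\[
\Gamma_A(\bar X)\le A^{C(1+k+|X|/\sqrt R)}(2/\sqrt R)^{7k}\,\Gamma_1(X)\le A^CR^{-3k}\,\Gamma_2(X).
\]
If $\diam X\ge R$, then $k\ge1$ or $|X|\ge\sqrt R$.
\end{proof}

\paragraph{Fields.}
Fields are $H^3$ functions on the torus with values in a real Hilbert space or its complexification. We write
\[
\|\xi\|_B^2=\|\xi\|^2_{L^2(B)}+\|\nabla\xi\|_{H^2(B)}^2,\qquad\|\xi\|_X^2=\sum_{B\in X}\|\xi\|_B^2,\qquad\|\xi\|_{X,\infty}=\max_{B\in X}\|\xi\|_B,
\]
where $\|\nabla\xi\|^2_{H^2}$ is the sum of $\|\partial^\alpha\xi\|^2_{L^2}$ over $1\le|\alpha|\le3$. This norm controls the $C^1(B)$ norm. Let $e_B$ be the indicator of $B$ mollified at radius $1/4$, so that $\sum_Be_B=1$.

An \emph{activity} $K(X,\xi)$ depends only on $\xi|_X$ and takes values in a finite-dimensional commutative Banach algebra. Its partition function is
\[
\Psi_K=\sum_{\{X_i\}\text{ disjoint}}\ \prod_iK(X_i),
\]
where the empty family contributes $1$. We also allow several labelled activities $K_\alpha$ with the same support $X_\alpha$.

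For a covariance kernel $\mathcal C$, let $J(B,B')$ be a large constant times the supremum of $\|\partial_x^\alpha\partial_y^{\alpha'}\mathcal C(x,y)\|$. The supremum is over $|\alpha|,|\alpha'|\le3$ and over $x,y$ within two blocks of $B,B'$ respectively.

\begin{lemma}\label{lem:gauss}
Let $\xi$ be a centred Gaussian field with covariance $\mathcal C$. Suppose that $K_\alpha(\xi+\zeta)$ is holomorphic in $\|\zeta\|_{X_\alpha,\infty}<1/2$ and bounded there by $a_\alpha e^{\Q_\alpha(\xi)}$, for all real $\xi$. Suppose that $\Q_\alpha$ is a real polynomial of degree two with nonnegative quadratic part, and that $\E\prod e^{\Q_\alpha}\le\prod c_\alpha$ for every disjoint family. Then $\E\Psi_K=\Psi_{K^\sharp}$ with
\[
|K^\sharp(Y)|\le\sum_{n\ge1}b_n(Y),\qquad a(X)=\sum_{X_\alpha=X}a_\alpha c_\alpha.
\]
The activity $K^\sharp(Y)$ involves only the $K_\alpha$ with $X_\alpha\subset Y$.
\end{lemma}
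\begin{proof}
Give each member of a disjoint family its own copy $\xi^{i}$ of the field. The forest formula \cite{BKen,AR} states that
\[
\E\prod_iK_{\alpha_i}(\xi)=\sum_{\text{forests }\mathcal F}\int_{[0,1]^{\mathcal F}}ds\ \E_s\prod_{ij\in\mathcal F}(\partial_i,\mathcal C\partial_j)\prod_iK_{\alpha_i}(\xi^i).
\]
Under $\E_s$ the copies $i,j$ have covariance $s_{ij}\mathcal C$. Here $s_{ii}=1$, and $s_{ij}$ is the minimum of $s$ on the path from $i$ to $j$, or zero if there is no path. The matrix $(s_{ij})$ is a convex combination of indicator matrices of equivalence relations. The right side factorises over the trees of $\mathcal F$. We let $K^\sharp(Y)$ be the sum of all single trees with union $Y$.

We contract a tree from its leaves. At a leaf the derivative is a functional bounded by $\|\cdot\|_{X_i,\infty}$. By the Hahn--Banach theorem it is a sum of functionals on the spaces $H^3(B)$, $B\in X_i$. The covariance maps each of these to a field. Using the $e_B$, we cut this field into pieces attached to the blocks of the parent polymer and supported within two blocks of them. The pieces have norms bounded by $J$. If $d_{i,B}$ pieces are attached to $B$, we apply Cauchy's estimate with radius $c/d_{i,B}$ for each normalised piece. This gives $C^{d_i}\prod_Bd_{i,B}!\,a_{\alpha_i}e^{\Q_{\alpha_i}(\xi^i)}$, and we continue towards the root.

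It remains to bound $\E_s\prod_ie^{\Q_{\alpha_i}(\xi^i)}$. For $P\ge0$ and a covariance $\mathcal C$, put $\mathcal K=P^{1/2}\mathcal CP^{1/2}$. If $\mathcal K<1$, then
\begin{multline*}
2\log\E e^{\frac12(\xi,P\xi)+(f,\xi)}=-\log\det(1-\mathcal K)+(f,\mathcal Cf)\\
+\big(P^{1/2}\mathcal Cf,(1-\mathcal K)^{-1}P^{1/2}\mathcal Cf\big).
\end{multline*}
This is convex in $\mathcal C$. So it suffices to consider the case where $(s_{ij})$ is the indicator of an equivalence relation. The expectation then factorises over the classes and is at most $\prod_ic_{\alpha_i}$.
\end{proof}

\paragraph{Marks.}
We treat several partition functions at once by using the algebra generated by commuting idempotents $\sigma_1,\sigma_2$. An element $a=a^\emptyset+a^1\sigma_1+a^2\sigma_2+a^{12}\sigma_1\sigma_2$ is a function of $(\sigma_1,\sigma_2)\in\{0,1\}^2$. For $\varpi\ge1$ the norm
\[
|a|_\varpi=|a^\emptyset|+\varpi(|a^1|+|a^2|)+\varpi^2|a^{12}|
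\]
is submultiplicative. There are two settings.
\begin{itemize}
\item[(D)] The mark $\sigma_1$ switches on a defect $\nu_1$ at $x_1$. The mark $\sigma_2$ switches on either a defect $\nu_2$ at $x_2$ or a \emph{probe}. A probe is a complex function $f$ supported within distance $r$ of $x_2$, with $\|f\|_\infty\le a(\beta,r)$ for a sufficiently small $a(\beta,r)>0$. The total defect is $\nu$, and $N=M+Q(\nu)$. We let $B_i$ be a block containing $x_i$, and start with $\varpi_0=1$.
\item[(N)] There is no defect, probe or second mark, and $M$ is replaced by $M+\sigma_1$. We start with $\varpi_0=|T|$.
\end{itemize}

\subsection{The loop gas}\label{sec:loops}
Put $\A=-\Delta(1-\Delta)^5$, and let $G_{\rm l}$ be the kernel of $\A^{-1}$ on functions of mean zero. Then
\[
G=G_1+G_{\rm s},\qquad G_1=G_{\rm l}-\frac5{|T|},\qquad G_{\rm s}=\sum_{j=1}^5(1-\Delta)^{-j}\delta_0.
\]
The kernel $G_{\rm s}$ is positive, and $G_{\rm s}(x)\le Ce^{-|x|/2}/|x|$.

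A \emph{loop} of winding number $k\ge1$ is a closed path $\omega:[0,k]\to T$. Let $P_x^k$ be the law of the Brownian bridge from $x$ to $x$ with variance $\lambda^2$ per unit time, and let $p_t$ be the heat kernel of $\frac12\Delta$ on $T$. For a function $\phi$ on $T$ write $\phi(\omega)=\int_0^k\phi(\omega(\tau))\,d\tau$. Define
\begin{gather*}
v(\omega,\omega')=h\sum_{a=0}^{k-1}\sum_{a'=0}^{k'-1}\int_0^1G_{\rm s}\big(\omega(\tau+a)-\omega'(\tau+a')\big)\,d\tau,\\
\mu(d\omega)=\sum_{k\ge1}\frac{2(-1)^{k-1}z^k}{k}\,p_{k\lambda^2}(0)\,e^{-W(\omega)-v_0(\omega)}\,dx\,P_x^k(d\omega).
\end{gather*}
Here $v_0\ge0$ is the analogous sum over pairs $a<a'$ within one loop. By the Feynman--Kac formula and the decomposition of permutations into cycles \cite{Gin}, the generating function $\sum_Nz^NZ_N$ for electrons with pair potential $hG_{\rm s}$ equals
\[
\sum_n\frac1{n!}\int\prod_i\mu(d\omega_i)\prod_{i<j}e^{-v(\omega_i,\omega_j)}.
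\]
A defect $\nu_i$ multiplies the weight of a loop by $1+\F_i=e^{hG_{\rm s}*\nu_i(\omega)}$. A probe multiplies it by $1+\F_2=\prod_{a=0}^{k-1}(1+f(\omega(a)))$.

Let $\pi(d\gamma)=\sum_n\frac1{n!}\mathsf u_n\prod_i\mu(d\omega_i)$ be the Mayer measure on clusters $\gamma=(\omega_1,\dots,\omega_n)$, where $\mathsf u_n$ is the Ursell function of $v$. Let $X(\omega)$ and $X(\gamma)$ be the sets of blocks visited. The notation $\phi(\gamma)$ and $k(\gamma)$ denotes sums over the loops of $\gamma$. We set
\[
\bar n=2z(2\pi\lambda^2)^{-3/2},\qquad m^2=h\bar n,
\]
and consider those $z$ for which $\delta/2\le m\le2\delta$. Then $z\asymp\beta^{3/2}$.

Let $\mathfrak h$ be the space of $L^2$ functions on $\R/\Z$ with mean zero. For a field $\eta(x,\tau)$ with values in $\R^3\otimes\mathfrak h$ put
\[
\theta_\eta(\omega)=\sqrt{h/g}\int_0^k\eta(\omega(\tau),\tau)\circ d\omega(\tau).
\]
This Stratonovich integral is defined for smooth $\eta$ and extends to $H^3$ fields by part (b) below. For a function $\F$ of one loop put
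\[
\tn\F=\sup_{k,X}e^{-2(k+|X|)}\big\|1_{X(\omega)=X}\,e^{-W(\omega)}\F\big\|_{L^2(dxP^k_x)}.
\]

\begin{lemma}\label{lem:loop}
Fix $A,q\ge1$ and let $\beta$ be small.
\begin{enumerate}
\item[(a)] There are $w_n(X)\ge0$ with $\|w_n\|_A\le C_A^nm^{2n}/h$ such that, for clusters of $n$ loops,
\[
\int_{X(\gamma)=X}\prod_i|\F^{(i)}(\omega_i)|\ |\pi|(d\gamma)\le w_n(X)\prod_i\tn{\F^{(i)}}.
\]
For $n=1$, restriction to $k\ge2$ gives an extra factor $Cz$ in the norm.
\item[(b)] On the event $X(\omega)\subset X$, and for $\|\zeta\|_{X,\infty}\le2$, we have in $L^q(P_x^k)$
\begin{gather*}
\|\theta_\eta\|\le C_qk\lambda\sqrt{h/g}\,\|\eta\|_X,\\
\big\|\exp\big(|W|(\omega)+h|G_{\rm s}*\nu_i|(\omega)+|\theta_\zeta(\omega)|\big)\big\|\le C_q(1+o(1))^k.
\end{gather*}
For $k=1$, both $e^{|W|(\omega)}-1$ and $\min(1,\diam\omega)$ are $o(1)$ in $L^q(P^1_x)$.
\item[(c)] Each $|\F_i|$ is at most the exponential in (b) times a function whose norm in $L^{5/2}(dxP_x^k)$ on $\{X(\omega)=X\}$ is at most $Chk|X|(1+o(1))^ke^{-d(X,B_i)/2}$.
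\end{enumerate}
\end{lemma}
\begin{proof}
The first half of the bridge, and the time reversal of the second half, have density at most $p_{k\lambda^2/2}(0)/p_{k\lambda^2}(0)\le C$ with respect to Brownian motion. By H\"older's inequality we may therefore work with Brownian motion. The number of successive exits from balls of radius $1/2$ in unit time has all exponential moments. So the number $|X_1|$ of blocks visited in unit time satisfies $\E e^{b|X_1|}\le C_b$ for every $b$.

(b) Khas'minskii's lemma \cite{Sim} states that if $\phi\ge0$ and $\sup_{x,s}\E_x\int_s^{s+1}\phi\le\alpha<1$ for paths started at $x$ at time $s$, then $\E\exp\int_0^k\phi\le(1-\alpha)^{-k}$. For $|W|$ and $h|G_{\rm s}*\nu_i|$ we have $\alpha=O(\sqrt\beta)$.

Write the Stratonovich integral as the It\^o integral plus $\frac12\lambda^2\int\operatorname{div}\eta\,d\tau$. On the given event we may insert $1_X(\omega(\tau))$ in both integrands. Now
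\[
\int_0^1\sup_B\big(|\eta|^2+|\nabla\eta|^2\big)\,d\tau\le C\|\eta\|_B^2.
\]
The first bound follows from the Burkholder--Davis--Gundy inequality. Moreover $\E\int_s^{s+1}1_X(|\zeta|^2+|\nabla\zeta|)\le C\,\E|X_1|\le C$. So Khas'minskii's lemma applies with $\alpha=o(1)$ to the quadratic variation and the drift of $\theta_\zeta$. The second bound follows from $\E e^{\mathcal M}\le(\E e^{2\langle\mathcal M\rangle})^{1/2}$ for continuous martingales $\mathcal M$. The statements for $k=1$ follow from $\alpha\to0$ and $\lambda\to0$.

(c) Under $dxP_x^k$ each $\omega(\tau)$ is distributed according to Lebesgue measure, and $G_{\rm s}\in L^{5/2}$. This gives the claim for a defect. For a probe, choose $a(\beta,r)$ small enough.

(a) By Penrose's inequality, $|\mathsf u_n|\le\sum_{\mathcal T}\prod v(\omega_i,\omega_j)$. For each loop fix its itinerary, that is, the connected sets $X_1,\dots,X_k$ of blocks visited in the successive unit time intervals. Put $s=\sum_a|X_a|$. At most $C^s$ itineraries of size $s$ pass through a given block. By the Markov property each has probability at most $C_b^ke^{-bs}$, for every $b$.

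Integrate the loops from the leaves of $\mathcal T$. At a loop $\omega'$ with parent $\omega$, apply H\"older's inequality with exponents $2$, $5/2$, $10$ to $e^{-W}\F$, $v(\omega,\cdot)$ and the indicator of the itinerary. As in (c), the norm of $v(\omega,\cdot)$ is at most
\[
Ch\sum_{a,a'}\ \sum_{B\in X_a,\,B'\in X'_{a'}}e^{-d(B,B')/2}.
\]
This has the form of Lemma~\ref{lem:tree} with multiplicities and $J_*\le Ch$. An itinerary has weight $C\bar nz^{k-1}e^{4s}(sC_b^ke^{-bs})^{1/10}$. Choose $b$ large in terms of $A$. Since $z\to0$, these weights have norm at most $C_A\bar n$. Finally $\bar n^nh^{n-1}=m^{2n}/h$.
\end{proof}

We take $\delta$ so small that the series in (a) converge with $A=16A_0$, also with further factors $C^n$. The mean density of the measure $k(\gamma)\pi(d\gamma)$ in $\R^3$ is continuous in $z$ and equals $\bar n(1+O(m^2)+o(1))$. Since $h\rho\ell^3=\delta^2(1+o(1))$, we can fix $z$, independently of $L$, so that this density equals $\rho\ell^3$.

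\paragraph{Sine-Gordon transformation.}
Let $\phi$ be Gaussian with covariance $hG_{\rm l}$, plus an independent constant uniform in $[0,2\pi)$. Put $\mathsf S=(-\partial_\tau^2)^{-1}$, a trace class operator on $\mathfrak h$. Let $\eta$ be an independent Gaussian field whose covariance is the Fourier multiplier
\[
D_0^\circ(p)=g\,(1+p^2)^{-5}P(p)\otimes\mathsf S,\qquad P(p)=p\otimes p/p^2,\quad P(0)=0.
\]
Both fields are in $H^3$. Write $Z^{\rm el}=e^{\beta I_L(\n_0+\nu)}Z_L$ and $\varrho=M/|T|$. We claim that
\begin{equation}\label{eq:SG}
Z^{\rm el}=z^{-N}\exp\Big(\frac{5hM^2}{2|T|}+\frac h2NG_1(0)+\frac h2(\nu,G_1*\nu)\Big)\,\mathcal Z,
\end{equation}
where
\begin{gather*}
\mathcal Z=\E_\eta\E_\phi\exp\Big(\mathcal V-i\varrho\int_T\phi-i(\phi,\nu)\Big),\\
\mathcal V=\int\pi(d\gamma)\,e^{i\phi(\gamma)+i\theta_\eta(\gamma)}\prod_{\omega\in\gamma}(1+\sigma_1\F_1)(1+\sigma_2\F_2).
\end{gather*}

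Indeed, $\eta=-\sqrt g\,\nabla\Theta$, where $\Theta$ has covariance $G_{\rm l}\otimes\mathsf S$. The chain rule along a closed loop gives $\theta_\eta(\omega)=\sqrt h\int\partial_\tau\Theta(\omega(\tau),\tau)\,d\tau$. The non-constant part of $\phi$ plus $\sqrt h\,\partial_\tau\Theta$ has covariance $hG_{\rm l}(x-y)\delta(\tau-\tau')$. So the Gaussian integral produces $\exp(-\frac h2\int_0^1(e_\tau,G_{\rm l}*e_\tau)\,d\tau)$, where $e_\tau=\sum_i\delta_{x_i(\tau)}-\nu$. This computation is exact for finitely many Fourier modes of $\Theta$ and passes to the limit by Lemma~\ref{lem:loop}(b).

The integral over the constant part of $\phi$ selects $N=M+Q(\nu)$ electrons. The prefactor in \eqref{eq:SG} accounts for the self-energies and for $G_1-G_{\rm l}$. Finally, the loop gas in given fields has partition function $e^{\mathcal V}$, because its Mayer series converges absolutely.

\subsection{Integration of the static field}\label{sec:static}
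For an activity $K(X,\eta)$ that is holomorphic on the set of $\eta+\zeta$ with $\eta$ real and $\|\zeta\|_{X,\infty}<1$, define
\[
\|K\|_{\kappa,\varpi}=\Big\|X\mapsto\sup_{\eta,\zeta}|K(X,\eta+\zeta)|_\varpi\,e^{-\kappa\|\eta\|_X^2}\Big\|_{A_0}.
\]
We call $K$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(K1)] Each $K(X,\cdot)$ is invariant under the time shifts $\eta\mapsto\eta(\cdot,\cdot+s)$.
\item[(K2)] The function $\Psi_{K^\emptyset}$ is invariant under translations of the rescaled crystal lattice, and $\overline{\Psi_{K^\emptyset}(\eta)}=\Psi_{K^\emptyset}(-\eta)$ for real $\eta$.
\item[(K3)] In setting (D), the components of $K(X)$ that contain $\sigma_i$ vanish unless $B_i\in X$.
\end{enumerate}
The symbol $\N$ denotes nonzero scalars, which do not depend on the marks.

\begin{proposition}\label{prop:static}
We have $\mathcal Z=\N e^{c_*}\E_\eta\Psi_{K_0}$ with $K_0$ admissible and $\|K_0\|_{1,\varpi_0}=o(1)$. In setting (N), $c_*=0$. In setting (D), $|c_*|_1\le C$ and $|c_*^{12}|\le C(1+d(B_1,B_2))^{-7}$.
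\end{proposition}

\begin{proof}
\emph{Step 1. Wells.}
Let $\chi$ be the convolution of $1_{[-\pi,\pi]}$ with the centred normal density of variance $h$. It is entire, $\sum_n\chi(t-2\pi n)=1$, and
\begin{equation}\label{eq:chi}
|\chi(t+is)|\le e^{(s^2-(|t|-\pi)_+^2)/2h},\qquad|1-\chi(t+is)|\le2e^{(s^2-(\pi-|t|)_+^2)/2h}.
\end{equation}
Let $x_B$ be the centre of $B$, and insert $1=\sum_{\mathsf n}\prod_B\chi(\phi(x_B)-2\pi\mathsf n_B)$ into $\mathcal Z$. Since $M$ and the charges are integers, the integrand is invariant under $(\phi,\mathsf n)\mapsto(\phi+2\pi,\mathsf n+1)$. We may therefore let the constant part of $\phi$ range over $\R$ and sum over $\mathsf n$ modulo constants.

Such a class is described by its jumps $u=(\mathsf n_{B'}-\mathsf n_B)$ between adjacent blocks. Let $u_B$ be the jumps at $B$, and put $|u|^2=\sum_B|u_B|^2$. Substitute
\[
\phi=\Phi+\phi',\qquad\Phi=2\pi\sum_B\mathsf n_Be_B,\qquad\phi'=\sqrt h\,\psi.
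\]
Then $\Phi(x_B)=2\pi\mathsf n_B$. On $B$, the function $\Phi-2\pi\mathsf n_B$ is determined by $u_B$, and each of its derivatives is $O(|u_B|)$. As $X(\omega)$ is connected and $k$ is an integer, $e^{i\Phi(\gamma)}$ depends only on the $u_B$ with $B\in X(\gamma)$. It equals $1$ if these vanish.

Let $\pi'$ be $\pi$ without the clusters that consist of one loop with $k=1$. Define
\[
\M=m^2+\M_1,\qquad(\psi,\M_1\psi)=h\int\pi'(d\gamma)\,\psi(\gamma)^2.
\]
By Lemma~\ref{lem:loop}(a), $\M_1$ is a real measure with $\sum_{B'}|\M_1|(B\times B')(1+d(B,B'))^7\le Cm^4$. We give $\psi$ the covariance $\mathcal C=(\A+\M)^{-1}$.

For small $m$, the polynomial $t(1+t)^5+m^2$ has one root $-m'^2$ with $m'\asymp m$, and its other roots are near $-1$. So $(\A+m^2)^{-1}$ is a Yukawa kernel of mass $m'$, convolved with a kernel that decays exponentially together with six derivatives. Its blockwise suprema, summed with weight $(1+md)^7$, are at most $Cm^{-2}$. Hence the Neumann series for $\mathcal C$ in $\M_1$ converges, and $J_*\le C(\delta)$. Also $\A+\M\ge\frac12(\A+m^2)$, so that $\E\|\psi\|_B^2\le C$ for large $L$.

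\emph{Step 2. The interaction.}
Put $\mathsf e=e^{i\phi}-1-i\phi'$, evaluated either at a point or on a cluster, and let
\[
\mathcal L_B=\bar n\int_B\big(\mathsf e+\tfrac12\phi'^2\big).
\]
Then the expectation over $\phi$ in $\mathcal Z$ equals
\begin{equation}\label{eq:shifted}
\N e^{c_*}\sum_u\E_\psi\Big[e^{-(\Phi,\A\Phi)/2h-(\psi,\A\Phi)/\sqrt h-i\varrho\int\Phi}\prod_B\chi(\phi'(x_B))e^{\mathcal L_B}\ e^{\sum_XU(X)}\Big].
\end{equation}
The constant $\exp\int\pi(d\gamma)$ is included in $\N$. With $\mathsf H(\gamma)=\prod_{\omega\in\gamma}(1+\sigma_1\F_1)(1+\sigma_2\F_2)-1$, we have $c_*=\int\mathsf H\,d\pi$. The sum $\sum_XU(X)$ consists of the five groups of terms listed below. A cluster is assigned to $X=X(\gamma)$ unless stated otherwise.

We claim that, for complex fields whose imaginary parts have $\|\cdot\|_{X,\infty}\le1$,
\begin{gather}
|U(X)|_{\varpi_0}\le w(X)\sum_{B\in X}E_B,\qquad\|w\|_{16A_0}\le\tfrac14,\label{eq:U}\\
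E_B=o(1)\big(1+S_B+\|\eta\|_B^2\big)+Cm^4\Big(\min(1,\sqrt h\|\psi\|_B)\|\psi\|_B^2+\frac{|u_B|^2}h\Big),\nonumber
\end{gather}
where $S_B=\|\psi\|_B^2+|u_B|^2/h$. In each case we use Lemma~\ref{lem:loop}, together with the bound $|\operatorname{Im}\phi(\gamma)|\le C\sqrt h\,k(\gamma)$.

(1) \emph{The term $\int\pi'(d\gamma)(\mathsf e(\gamma)+\frac12\phi'(\gamma)^2)$.} If $u=0$ on $X$, the integrand is at most $Ce^{|\operatorname{Im}\phi(\gamma)|}\min(|\phi'(\gamma)|^2,|\phi'(\gamma)|^3)$. Otherwise it is at most $Ce^{|\operatorname{Im}\phi(\gamma)|}(1+|\phi'(\gamma)|^2)$. The weights of $\pi'$ have norm at most $Cm^4/h$. This gives the second part of $E_B$.

(2) \emph{The term $\int_{k=1}\mu(d\omega)\mathsf e(\omega)-\bar n\int dx\,P^1_x(d\omega)\,\mathsf e(\omega(0))$.} On $\{X(\omega)=X\}$ we have
\[
|\mathsf e(\omega(0))|\le Ch\sum_{B\in X}S_B,\qquad|\mathsf e(\omega)-\mathsf e(\omega(0))|\le Ch|X|\min(1,\diam\omega)\sum_{B\in X}S_B.
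\]
The two measures have ratio $(1+o(1))e^{-W(\omega)}$. So this term contributes $o(1)S_B$.

(3) \emph{The linear term $i\int\pi(d\gamma)\phi'(\gamma)-i\varrho\int\phi'=i\int\phi'\,d(\mathfrak r-\varrho)$.} The measure $\mathfrak r$ has period $1/\ell$, and its total variation per period cell is at most $C\bar n\ell^{-3}$. Its mean $\bar{\mathfrak r}$ satisfies $\bar{\mathfrak r}-\varrho\to0$ as $L\to\infty$, by the choice of $z$. The periodic Green's function is square integrable. Hence $\mathfrak r-\bar{\mathfrak r}=\Delta\mathfrak f$ with $\|\mathfrak f\|_{L^2(B)}\le C\bar n\ell^{-2}$. We assign
\[
i\sqrt h\int_B\big(\mathfrak f\Delta\psi+(\bar{\mathfrak r}-\varrho)\psi\big)
\]
to $\{B\}$. By \eqref{eq:scales}, $\sqrt h\,\bar n\ell^{-2}=O(\beta^{1/4})$, so this is $o(1)\|\psi\|_B$. In setting (N) the extra term $-i\sigma_1\sqrt h|T|^{-1}\int_B\psi$ has norm at most $C\sqrt h\|\psi\|_B$.

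(4) \emph{The term $\int\pi(d\gamma)e^{i\phi(\gamma)}(e^{i\theta_\eta(\gamma)}-1)$.} A simultaneous time shift of all loops preserves $\pi$, $X(\gamma)$ and $\phi(\gamma)$. Hence the continuous linear functional
\[
\eta\mapsto\int_{X(\gamma)=X}\pi(d\gamma)\,e^{i\phi(\gamma)}\theta_\eta(\gamma)
\]
is invariant under time shifts. It vanishes because $\eta$ has time average zero. We may therefore subtract $i\theta_\eta$ in the integrand. Since $|e^{i\theta}-1-i\theta|\le|\theta|^2e^{|\operatorname{Im}\theta|}$, this term contributes $C\lambda^2g^{-1}\|\eta\|_B^2=o(1)\|\eta\|_B^2$.

(5) \emph{The terms $\int\pi(d\gamma)\mathsf H(\gamma)(e^{i\phi(\gamma)+i\theta_\eta(\gamma)}-1)$ and $-i(\phi,\nu)$.} In the first, we assign a component containing $\sigma_i$ to $X(\gamma)$ together with $B_i$. Telescoping the product in $\mathsf H$ and using Lemma~\ref{lem:loop}(c) gives a factor $he^{-d(X(\gamma),B_i)/2}$. For $\mathsf H^{12}$ this is available for either $i$, and we take the geometric mean. The resulting weights have norm at most $C$, which proves the bounds on $c_*$. The bracket gives a further factor $C(\sqrt h\|\psi\|_X+o(1)\|\eta\|_X+\sum_{B\in X}|u_B|)$.

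In the second term we may subtract $2\pi\mathsf n_B$ from $\phi(y_k)$, where $y_k\in B$, since the charges are integers. We assign the part due to $\nu_i$ to $\{B_i\}^+$. It satisfies the same bound. As $|u_B|\le hS_B$, both terms fit the first part of $E_B$. This proves \eqref{eq:U}.

\emph{Step 3. Contours.}
Call two bonds with nonzero jump connected if they share a block. The components of $u$ are its \emph{contours}, and they have disjoint supports. Each contour sums to zero around every triangle of mutually adjacent blocks, since any two bonds of a triangle share a block.

A contour with fewer than $\LL/10$ blocks is \emph{small}. It lies in a box, and so it is the jump field of a function $\mathsf n$ vanishing outside that box. We merge all other contours into one \emph{large} contour, which is then also a jump field. We add a fixed block to the support of the large contour, so that two large contours always overlap.

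The first exponential in \eqref{eq:shifted} is a product over contours. The factor of a contour depends on $\psi$ only on its support. A large contour with $|u|^2=j$ has at most $10j/\LL$ components, each of which costs a power of $\LL$ to place and to link. So, for small and large contours alike, the sum of $\Gamma_A$ over those with $|u|^2=j$ through a given block is at most $(CA)^j$.

The phase $e^{-i\varrho\int\Phi}$ of a contour has norm at most $C|u|^8$. In setting (N) this holds because $|\int\Phi|\le C|u|^8$ for a small contour and $|T|\le C|u|^6$ for a large one.

For $u_B=0$ write $\chi e^{\mathcal L_B}=1+(\chi e^{\mathcal L_B}-1)$. Expand the product over these blocks, and expand $e^{\sum U}$ in a power series. Group the contours, the chosen blocks and the polymers of the $U$'s into components connected by overlap. This writes the sum in \eqref{eq:shifted} as $\E_\psi\Psi_K$, with activities $K_{Y,u}(\psi,\eta)$ labelled by the support $Y$ and the jumps $u$ inside it.

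\emph{Step 4. Pointwise bounds.}
For real $\psi$ put $H_B=h^{-1}\|\nabla\phi\|^2_{H^2(B)}$ and
\[
\mathfrak q_B=\tfrac12m^2\|\psi\|_{L^2(B)}^2-c_1m^2\psi(x_B)^2+C_1m^2H_B.
\]
For $c_1$ small and $C_1$ large, the quadratic part of $\mathfrak q_B$ is nonnegative. In particular $\mathfrak q_B\ge0$ if $u_B=0$.

For $\|\operatorname{Im}\psi\|_B\le1$ we have, with the real parts of the fields on the right,
\[
\operatorname{Re}\mathcal L_B\le C+\tfrac12m^2\|\psi\|^2_{L^2(B)}-\frac{m^2}{2h}\int_B(1-\cos\phi).
\]
On $B$ we have $1-\cos\phi\ge\frac12(1-\cos\phi'(x_B))-ChH_B$. Also
\[
\tfrac14m^2(1-\cos t)+\tfrac12(|t|-\pi)_+^2\ge c_1m^2t^2\qquad(t\in\R).
\]
With \eqref{eq:chi} this gives $|\chi e^{\mathcal L_B}|\le Ce^{\mathfrak q_B}$. If $u_B=0$, then moreover
\[
|\chi e^{\mathcal L_B}-1|\le o(1)\,e^{\mathfrak q_B+m^4\|\psi\|_B^2}.
\]
Indeed, if $\|\psi\|_B\le h^{-1/10}$, then $\mathcal L_B=O(h^{1/5})$ and $\chi=1+o(1)$. Otherwise $e^{-m^4\|\psi\|_B^2}=o(1)$.

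For the stars \eqref{eq:star} we use
\[
E_B^r/r!\le E_Be^{E_B}\le o(1)\exp\big(Cm^4S_B+\tfrac12\|\eta\|_B^2\big).
\]
The factor $o(1)$ arises because $\sqrt h\|\psi\|_B^3e^{-m^4\|\psi\|_B^2}$ and $h^{-1}|u_B|^2e^{-m^4|u_B|^2/h}$ are both $o(1)$.

A shift of $\psi$ of norm at most one changes $\mathfrak q_B$ by at most $C+m^3S_B/4$. It changes $(\psi,\A\Phi)/\sqrt h$ by at most $m^3|u|^2/4h$. Hence, for real $\psi,\eta$ and complex shifts of norm less than one,
\[
|K_{Y,u}(\psi+\zeta,\eta+\zeta')|_{\varpi_0}\le a(Y,u)\,e^{\Q_{Y,u}(\psi)+\|\eta\|_Y^2},
\]
where
\[
\Q_{Y,u}=-\frac{(\Phi,\A\Phi)}{2h}-\frac{(\psi,\A\Phi)}{\sqrt h}+\sum_{B\in Y}(\mathfrak q_B+m^3S_B)+c_2m^2\frac{|u|^2}h.
\]
The small constant $c_2$ is chosen in Step 5. The number $a(Y,u)$ is a sum over connected families. In it a block has weight $o(1)$, a star has weight $o(1)\prod w(X_i)$, and a contour has weight $(Ce^{-c_2m^2/h})^{|u|^2}$. Lemma~\ref{lem:tree} gives $\|\sum_ua(\cdot,u)\|_{4A_0}=o(1)$.

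\emph{Step 5. The Gaussian integral.}
Consider a disjoint family with union $Y$, total jump field $u$, and $\Q=\sum\Q_{Y_i,u_i}$. Use $\mathfrak q_B\ge0$ for $B\notin Y$ and the bound on $\M_1$. This gives
\begin{multline*}
\Q-\tfrac12(\psi,(\A+\M)\psi)\le-\frac{(\phi,\A\phi)}{2h}+c_2m^2\frac{|u|^2}h\\
+\sum_B\big(C_1m^2H_B-c_1m^2\psi(x_B)^2+2m^3S_B\big),
\end{multline*}
where the sum is over all blocks. Now $\sum_BH_B\le(\phi,\A\phi)/h$. Since $2\pi\mathsf n_B=\phi(x_B)-\sqrt h\psi(x_B)$, we also have
\[
\sum_BS_B\le C\sum_B\big(H_B+\psi(x_B)^2\big).
\]
So for small $c_2$ and $m$,
\begin{equation}\label{eq:stab}
\Q-\tfrac12(\psi,(\A+\M)\psi)\le-\frac{(\phi,\A\phi)}{4h}-\frac{c_1}2m^2\sum_B\psi(x_B)^2\le0.
\end{equation}
Completing the square, $\E e^\Q$ is at most the determinant factor of the quadratic part $\Q_2$ of $\Q$. Taking $u=0$ in \eqref{eq:stab} shows that $\Q_2\le\frac12(1-c)(\psi,(\A+\M)\psi)$, with $c$ independent of $m$. Therefore
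\[
\E e^\Q\le e^{C\E\Q_2}\le e^{Cm^2|Y|}\le2^{|Y|}.
\]
Lemmas~\ref{lem:gauss} and \ref{lem:tree} now give $K_0$ with $\|K_0\|_{1,\varpi_0}=o(1)$.

Property (K3) holds by construction. Property (K2) holds because $\Psi_{K_0^\emptyset}$ is a real multiple of the original expectation over $\phi$, and complex conjugation acts there as $(\phi,\eta)\mapsto(-\phi,-\eta)$. Property (K1) holds except for the components containing a probe. By (K3), $\Psi_{K_0}$ is affine in those components. The other components and the law of $\eta$ are invariant under time shifts. We may therefore replace the probe components by their averages over time shifts, without changing $\E_\eta\Psi_{K_0}$.
\end{proof}

\subsection{Integration of the unscreened field}\label{sec:rg}
Fix a smooth radial function $0\le\vartheta\le1$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. For $j\ge1$ put
\[
D_j^\circ(p)=g\,\vartheta(p)(1+p^2/R^{2j})^{-5}P(p)\otimes\mathsf S.
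\]
Let $\Pi$ be a real symmetric convolution operator on $T_j$ that commutes with time shifts. Put $\|\Pi\|_*=\int\|\Pi(x)\|(1+|x|)^7dx$. For $\|\Pi\|_*\le1$, let $\E_{j,\Pi}$ be the Gaussian expectation with covariance $(1-D_j^\circ\Pi)^{-1}D_j^\circ$. Thus $\E_\eta=\E_{0,0}$. In setting (D), the marked blocks of $T_{j+1}$ are those containing the marked blocks of $T_j$.

\begin{proposition}\label{prop:rg}
There are $R$, $g$ and $\eps_0>0$, depending only on $\epsilon$, with the following property. Let $\LL_j\ge100R$, $1\le\kappa\le2$ and $\|\Pi\|_*\le1/2$. Let $K$ be admissible with $\|K\|_{\kappa,\varpi}\le\eps\le\eps_0$. Then
\[
\E_{j,\Pi}\Psi_K=\N\exp\Big(\sum_YV(Y,0)\Big)\,\E_{j+1,\Pi'}\Psi_{K'},
\]
where $K'$ is admissible, $V$ satisfies (K3), and
\[
\big\||V(\cdot,0)|_\varpi\big\|_4\le C\eps,\qquad\|\Pi'\|_*\le\|\Pi\|_*+C\eps,\qquad\|K'\|_{\kappa+\eps^{1/4},\varpi'}\le\eps/2.
\]
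In setting (D), $\varpi'=R^{3-\epsilon/2}\varpi$ if $d(B_1,B_2)\ge R$, and $\varpi'=\varpi$ otherwise. In setting (N), $\varpi\ge R$ is assumed and $\varpi'=\varpi/R$.
\end{proposition}

\begin{proof}
\emph{Step 1. Fluctuation integral.}
Write $D^\circ=D_j^\circ$ and $t=\vartheta(Rp)$. Split the covariance as $\tilde D+\Sigma$, where
\[
\tilde D=(1-tD^\circ\Pi)^{-1}tD^\circ,\qquad\Sigma=(1-t)(1-D^\circ\Pi)^{-1}D^\circ(1-t\Pi D^\circ)^{-1}.
\]
At each $p$, diagonalising $(D^\circ)^{1/2}\Pi(D^\circ)^{1/2}$ shows that $0\le\Sigma\le2(1-t)D^\circ$. In particular
\begin{equation}\label{eq:Sigma}
\Sigma\le CgR^2p^2,\qquad\Sigma\le Cg(1+p^2)^{-5}\mathsf S.
\end{equation}
Since $1-t=0$ for $|p|\le1/R$, we may replace $D^\circ$ by $(1-\vartheta(2Rp))D^\circ$ in the formula for $\Sigma$. This symbol is smooth. Its kernel and six derivatives are bounded by $gC(R)(1+|x|)^{-11}$. The Neumann series therefore converge in $\|\cdot\|_*$, and $\Sigma$ has $J_*\le1$ if $g$ is small in terms of $R$.

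Let $\xi$ have covariance $\Sigma$. For a polymer $X$ put $\mathsf w=1-\min(1,\operatorname{dist}(\cdot,X))^2$. This function equals $1$ on $X$, vanishes outside $X^+$, and satisfies $|\nabla\mathsf w|^2\le4(1-\mathsf w)$. For real $\eta$,
\[
\|\eta+\xi\|_X^2\le\int\mathsf w|\eta|^2+2(\mathsf w\eta,\xi)+2\|\nabla\eta\|^2_{H^2(X)}+2\|\xi\|_{X^+}^2.
\]
By \eqref{eq:Sigma},
\[
(\mathsf w\eta,\Sigma\,\mathsf w\eta)\le CgR^2\int_{X^+}\big((1-\mathsf w)|\eta|^2+|\nabla\eta|^2\big),\qquad\E e^{8\|\xi\|_{X^+}^2}\le e^{Cg|X^+|}.
\]
The Cauchy--Schwarz inequality gives, for small $g$,
\begin{gather}\label{eq:reg}
\E e^{\kappa\|\eta+\xi\|_X^2}\le2^{|X^+|}G^\sharp(X^+,\eta),\\
G^\sharp(Y,\eta)=\exp\big(\kappa\|\eta\|^2_{L^2(Y)}+5\|\nabla\eta\|^2_{H^2(Y)}\big).\nonumber
\end{gather}
Note that the coefficient of $\|\eta\|_{L^2}^2$ has not increased.

In $\Psi_K(\eta+\xi)$, group the polymers $X_i$ into families for which the $X_i^+$ are connected by overlap. Regard each family as a labelled polymer with support $\bigcup X_i^+$ and $\Q_\alpha=\kappa\sum_i\|\eta+\xi\|^2_{X_i}$. By \eqref{eq:reg}, Lemma~\ref{lem:gauss} applies, and $G^\sharp$ is multiplicative on disjoint polymers. With Lemma~\ref{lem:tree} we obtain $\E\Psi_K(\eta+\xi)=\Psi_{K^\sharp}(\eta)$, where
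\begin{equation}\label{eq:Ksharp}
|K^\sharp(Y,\eta+\zeta)|_\varpi\le\mathsf k(Y)G^\sharp(Y,\eta)\quad\text{for }\|\zeta\|_{Y,\infty}<\tfrac12,\qquad\|\mathsf k\|_8\le C\eps.
\end{equation}
Properties (K1)--(K3) are preserved. By (K1), the derivative of $K^\sharp(Y,\cdot)$ at $0$ is invariant under time shifts, so it vanishes.

\emph{Step 2. Extraction.}
For complex $\eta$ with all $\|\eta\|_B<1/2$, the Mayer series gives $\Psi_{K^\sharp}=\exp\sum_YV(Y,\eta)$, where $V(Y)$ collects the clusters with union $Y$. By Lemma~\ref{lem:tree}, $\|\sup|V-K^\sharp|_\varpi\|_4\le C\eps^2$, the supremum being over this ball. Define
\[
U(Y,\eta)=V(Y,0)+\tfrac12\,\partial^2V^\emptyset(Y,0)(\eta,\eta),
\]
and define $\dot\Pi$ by $(\eta,\dot\Pi\eta)=\sum_Y\partial^2V^\emptyset(Y,0)(\vartheta\eta,\vartheta\eta)$, where $\vartheta$ acts as a Fourier multiplier.

The sum of the $\partial^2V^\emptyset(Y,0)$ is the Hessian of $\log\Psi_{(K^\sharp)^\emptyset}$ at $0$. By (K2) it is real and invariant under a lattice of spacing at most one. So it couples two distinct momenta only if they differ by at least $2\pi$. Since $\vartheta$ vanishes for $|p|\ge2$, the operator $\dot\Pi$ is a convolution. Cauchy's estimate bounds its kernel by
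\[
\|\dot\Pi(x-y)\|\le C\sum_Y\sup|V^\emptyset(Y)|\,(1+\operatorname{dist}(x,Y))^{-20}(1+\operatorname{dist}(y,Y))^{-20}.
\]
Hence $\|\dot\Pi\|_*\le C\eps$.

A field with covariance $\tilde D$ satisfies $\vartheta\eta=\eta$. So the quadratic part of $\sum_YU(Y)$ can be absorbed into the Gaussian measure, where it replaces $\Pi$ by $\Pi+\dot\Pi$. Now rescale by $\eta(x)=R^{-3/2}\eta'(x/R)$, which is an isometry in $L^2$. Then $tD_j^\circ$ becomes $D_{j+1}^\circ$. The operator $\Pi+\dot\Pi$ becomes an operator $\Pi'$ whose norm $\|\cdot\|_*$ is no larger.

It remains to write $e^{-\sum U}\Psi_{K^\sharp}=\Psi_{K'}(\eta')$. Expand the exponential in a power series. Give each factor $K^\sharp(Y)$ and $U(Y)$ the support $\bar Y$, and let $K'$ collect the components connected by overlap. Then $K'$ is admissible.

\emph{Step 3. Contraction.}
By Sobolev's inequality, $\|\eta\|_B\le CR^{-3/2}\|\eta'\|_{\bar B}$. So complex shifts of $\eta'$ of norm less than one are allowed in \eqref{eq:Ksharp}. For disjoint $Y_i$ with $\bar Y_i\subset Y'$ we have $\prod_iG^\sharp(Y_i,\eta)\le e^{\kappa\|\eta'\|^2_{Y'}}$, because derivatives gain factors $1/R$.

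Moreover, $|U(Y)|_\varpi\le C\sup|V(Y)|_\varpi\sum_{B\in\bar Y}(1+\|\eta'\|_B^2)$. We use stars with $E_B=\eps^{1/4}(1+\|\eta'\|_B^2)$ and $E_B^r/r!\le e^{E_B}$. By Lemma~\ref{lem:geo}, the corresponding weights $w$ have $\|w\|_{4A_0}\le C(R)\eps^{3/4}$. By Lemma~\ref{lem:tree}, all terms of $K'$ with at least two factors have total norm at most $C(R)\eps^{3/2}$ in $\|\cdot\|_{\kappa+\eps^{1/4},\varpi'}$.

The remaining terms are $\sum_{\bar Y=Y'}(K^\sharp(Y)-U(Y))$. Replacing $V$ by $K^\sharp$ in $U$ costs $C(R)\eps^2$. We are left with Taylor remainders of $K^\sharp(Y,\cdot)$ at $0$. They are of order $s=3$ for the component $\emptyset$ and of order $s=2$ for the other components.

In the norm $|\cdot|_\varpi$, such a remainder at $\eta+\zeta$ is at most
\[
C\mathsf k(Y)\|\eta+\zeta\|_{Y,\infty}^s\,G^\sharp(Y,\eta).
\]
This follows from Cauchy's estimate if $\|\eta+\zeta\|_{Y,\infty}\le1/4$. Otherwise it follows by bounding each term separately.

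If $|Y|\le R$, then $G^\sharp(Y,\eta)\le e^{CR^{-2}\|\eta'\|^2_{\bar Y}}$. The remainder is then at most $CR^{-3s/2}\mathsf k(Y)e^{\kappa\|\eta'\|^2_{\bar Y}}$. If $|Y|>R$, we bound each term by $C\mathsf k(Y)e^{\kappa\|\eta'\|_{\bar Y}^2}$, and Lemma~\ref{lem:geo} supplies a factor $2^{-R}\le R^{-6}$.

We now sum over $Y$ with $\bar Y$ containing a given block, using Lemma~\ref{lem:geo}. In general this costs $(4R)^3$. For the marked components in setting (D) it costs nothing, since $Y$ contains a marked block. For the component $12$ with $d(B_1,B_2)\ge R$ we gain a further $R^{-3}$, since $\diam Y\ge R$. The contributions to the new norm, divided by $C\eps$, are therefore at most
\[
\begin{array}{ll}
R^3R^{-9/2}&\text{for the component }\emptyset,\\
R^{-3}\varpi'/\varpi\le R^{-\epsilon/2}&\text{for the components $1$ and $2$ in (D)},\\
\max(R^{-3},\,R^{-6}R^{6-\epsilon})&\text{for the component $12$ in (D)},\\
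R^3R^{-3}R^{-1}&\text{for the component $1$ in (N)}.
\end{array}
\]
The constant $C$ is independent of $R$. We choose $R$ large, then $g$ small, and then $\eps_0$ small.
\end{proof}

Decrease $\eps_0$ if necessary, and let $\beta$ be so small that $\|K_0\|_{1,\varpi_0}\le\eps_0$. Iterate Proposition~\ref{prop:rg} with $\eps_j=2^{-j}\eps_0$. The increments of $\kappa$ and $\|\Pi\|_*$ are summable, so the hypotheses persist. Put $c_j=\sum_YV_j(Y,0)$.

We stop at the first level $j_L$ with $\LL_{j_L}<100R$. That torus has a bounded number of blocks. For small $g$ we get $|\E_{j_L,\Pi}\Psi_{K_{j_L}}-1|_{\varpi_{j_L}}\le C(R)\eps_{j_L}$, and we let $c_{j_L}$ be the logarithm of this expectation. Thus
\begin{equation}\label{eq:total}
\mathcal Z=\N e^{\mathfrak c},\qquad\mathfrak c=c_*+\sum_{j=0}^{j_L}c_j.
\end{equation}
All marked components of $c_j$ are bounded by $C(R)\eps_j$. In setting (D) this follows from (K3). In setting (N) it follows from $\varpi_j=|T|R^{-j}\ge|T_j|$.

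In setting (D), let $d_j$ be the distance between the marked blocks at level $j$, so that $R^j(1+d_j)\ge c(1+d_0)$. By (K3),
\[
|c_j^{12}|\le C(R)\,\eps_j\,\varpi_j^{-2}(1+d_j)^{-7}.
\]
Up to the first level $j_*$ with $d_{j_*}<R$, we have $\varpi_j^2=R^{(6-\epsilon)j}$. After it, $\varpi_j^2=R^{(6-\epsilon)j_*}$ and $R^{j_*+1}\ge c(1+d_0)$. Hence, uniformly in large $L$ and in the positions $x_1,x_2$,
\begin{equation}\label{eq:decay}
|\mathfrak c^1|+|\mathfrak c^2|\le C(R),\qquad|\mathfrak c^{12}|\le C(R)(1+d_0)^{-6+\epsilon}.
\end{equation}

\subsection{Passage to the limit}
From now on $\beta$ is fixed, and constants may depend on it.

\begin{lemma}\label{lem:conv}
The marked components of $\mathfrak c$ converge as $L\to\infty$. In setting (D) the points $x_1,x_2$ and the probe are fixed, and the positions of the defect charges may vary with $L$ provided they converge.
\end{lemma}
\begin{proof}
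A finite set $X$ of unit cubes of $\R^3$ is a polymer of $T_j$ for all large $L$. We show by induction on $j$ that $K_j(X,\eta)$ converges for all such $X$ and all $\eta$, and that $\Pi_j$ converges in $L^1$. In setting (N) the component $1$ is first multiplied by $|T|$, and the bounds above apply to this product.

We use two observations. First, a bound in $\|\cdot\|_2$ implies that the polymers through a given block with diameter larger than $r$ contribute $O(r^{-7})$. So termwise convergence implies convergence of sums through a block.

Second, suppose that the covariance kernels converge locally uniformly with three derivatives in each variable, and that their traces converge. Then the Gaussian measures converge weakly on $H^3$ of any box. Our integrands are holomorphic with uniform bounds, hence locally equicontinuous. They are uniformly integrable, because the Gaussian estimates behind \eqref{eq:stab} and \eqref{eq:reg} hold with a margin. So pointwise convergence of the integrands implies convergence of the integrals. For the covariances used here, the traces converge because the high time frequencies are dominated by $\mathsf S$.

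For $j=0$, note that the free loop measure on $\{X(\omega)=X\}$ is the same on $T$ as on $\R^3$, and that $G_{\rm s}$ converges. By Lemma~\ref{lem:loop} and dominated convergence, $U(X)$, $\M_1$ and $c_*$ converge. The covariance $\mathcal C$ converges term by term in its Neumann series. Also $\varrho\to\rho\ell^3$, and for large $L$ no large contour fits in $X$. The activity $K_0(X)$ is a dominated sum of Gaussian integrals of objects inside $X$, so it converges.

Assume the claim at level $j$. Then $\Sigma$ converges term by term in its Neumann series. Hence $K^\sharp(Y)$, $V_j(Y)$ and $U(Y)$ converge, since each is built from polymers inside $Y$. The kernel $\dot\Pi$ converges pointwise by the first observation, and in $L^1$ by the bound on $\|\dot\Pi\|_*$. Finally, $K_{j+1}(Y')$ is built from the finitely many $Y$ with $\bar Y\subset Y'$. This completes the induction.

In setting (D) the marked components of $c_j$ are sums through a fixed block, so they converge. In setting (N) write
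\[
c_j^1=\frac1{|T|}\sum_B\sum_{Y\ni B}\frac{|T|\,V_j^1(Y,0)}{|Y|}.
\]
Polymers of diameter larger than $r$ contribute $O(r^{-7})$. Blocks within distance $r$ of a seam contribute $O(r/\LL_j)$. Unit translations are symmetries of the crystal, since $\ell$ is an integer. So, for large $L$, the remaining inner sums all equal the one at the origin. Thus $c_j^1$ converges. In both settings the bound $C(R)\eps_j$ allows us to sum over $j$, and $j_L\to\infty$.
\end{proof}

The limits do not depend on the sequence $M_L$, because two sequences can be interlaced.

\subsection{Proofs of Theorems~\ref{thm:mu} and \ref{thm:main}, and of Corollary~\ref{cor}}
In setting (N), equations \eqref{eq:SG} and \eqref{eq:total} give
\[
\frac{Z_L(0,M+1;0)}{Z_L(0,M;0)}=z^{-1}\exp\Big(\frac{5h(2M+1)}{2|T|}+\frac h2G_1(0)+\mathfrak c^1\Big).
\]
The kernel $G_1$ converges locally uniformly. So the ratio has a positive limit, which we call $e^{-\beta\mu_\#}$.

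In setting (D) the same equations show that $Z^{\rm el}(\nu,M+Q(\nu))/Z^{\rm el}(0,M)$ has a positive limit, where $\nu$ is a defect or a sum of two. The difference $I_L(\n_0+\nu)-I_L(\n_0)$ converges as well. Indeed, $G_L*\n_0$ does not depend on $L$, and $G_L(x)-|x|^{-1}\to0$ locally uniformly. We may therefore define
\[
\G(\nu)=\lim_{L\to\infty}\big[F_L(\nu,M+Q(\nu))-F_L(0,M)\big]-\mu_\#Q(\nu).
\]
Take $M=N_L+q-Q(\nu)$. Since $F_L(0,M)-F_L(0,N_L)\to\mu_\#(q-Q(\nu))$, we obtain \eqref{eq:main}. Subtracting the cases $q=1$ and $q=0$ gives Theorem~\ref{thm:mu}.

Now let $f$ be continuous with compact support, and use the probe $tf$ with $|t|\,\|f\|_\infty\le a(\beta,r)$. Then
\begin{equation}\label{eq:probe}
\frac{Z_L(\nu,M+Q(\nu);tf)}{Z_L(\nu,M+Q(\nu);0)}=e^{\mathfrak c^2+\mathfrak c^{12}},\qquad\frac{Z_L(0,M;tf)}{Z_L(0,M;0)}=e^{\mathfrak c^2}.
\end{equation}
These polynomials in $t$ are uniformly bounded on the disc by \eqref{eq:decay}, and they converge by Lemma~\ref{lem:conv}. Hence their coefficients $\int f^{\otimes n}d\rho^{(n)}/n!$ converge. The measures are positive and symmetric, so polarisation gives vague convergence. This proves Theorem~\ref{thm:main}.

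Lemma~\ref{lem:conv} allows convergent positions, and the difference of repulsion energies converges uniformly on $\mathcal Y$. So the left side of \eqref{eq:main} converges along every convergent sequence $y_L\to y$ in $\mathcal Y$. By interlacing with the constant sequence, the limit is $\G(\nu_y)+\mu_\#q$. On a compact set this implies uniform convergence and continuity of the limit. The statements about minimisers follow, which proves Corollary~\ref{cor}.\qed

\subsection{Proof of Theorem~\ref{thm:loc}}
(i) Use setting (D) with the defects $\nu$ and $\nu'$. Form the second difference of $\beta F_L$ in $\sigma_1,\sigma_2$. The terms of \eqref{eq:SG} that are additive in the defects cancel. So does their repulsion with the host, because the supports of $\nu$ and $\nu'$ are disjoint. The mutual repulsion $h(\nu,G*\nu')$ combines with the prefactor of \eqref{eq:SG}. The second difference is therefore
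\[
h(\nu,G_{\rm s}*\nu')-\operatorname{Re}\mathfrak c^{12}.
\]
The first term decays exponentially, and the second is bounded by \eqref{eq:decay}. Now let $L\to\infty$.

(ii) By \eqref{eq:decay}, the two functions in \eqref{eq:probe} differ by at most $C(1+|x|)^{-6+\epsilon}$ on the disc. Cauchy's estimate gives
\begin{equation}\label{eq:finite}
\Big|\int f^{\otimes n}\,d\big(\rho^{(n)}_{L,\nu,M+Q(\nu)}-\rho^{(n)}_{L,0,M}\big)\Big|\le C_{n,r}\|f\|_\infty^n(1+|x|)^{-6+\epsilon}.
\end{equation}
This holds for all large $L$ and all $x\in\Lambda_L$, with $|x|$ the distance on the torus. Let $L\to\infty$.

(iii) For $n=1$ the signed measure in \eqref{eq:finite} has total mass exactly $Q(\nu)$. Decompose it with a continuous $\Z^3$-periodic partition of unity. Each term converges by Theorem~\ref{thm:main}, and \eqref{eq:finite} gives a summable majorant. By dominated convergence the limit has finite total variation and total mass $Q(\nu)$.\qed

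\begin{thebibliography}{99}
\small
\bibitem{AR} A. Abdesselam and V. Rivasseau, Trees, forests and jungles: a botanical garden for cluster expansions, in \emph{Constructive Physics}, Lecture Notes in Phys. 446, Springer, 1995.
\bibitem{AM} A. Alastuey and Ph. A. Martin, Absence of exponential clustering in quantum Coulomb fluids, Phys. Rev. A 40 (1989).
\bibitem{Br} D. Brydges, A rigorous approach to Debye screening in dilute classical Coulomb systems, Comm. Math. Phys. 58 (1978).
\bibitem{BF} D. Brydges and P. Federbush, Debye screening, Comm. Math. Phys. 73 (1980).
\bibitem{BF2} D. Brydges and P. Federbush, Debye screening in classical Coulomb systems, in \emph{Rigorous Atomic and Molecular Physics}, Plenum, 1981.
\bibitem{BKe} D. Brydges and G. Keller, Absence of Debye screening in the quantum Coulomb system, J. Stat. Phys. 76 (1994).
\bibitem{BKen} D. Brydges and T. Kennedy, Mayer expansions and the Hamilton--Jacobi equation, J. Stat. Phys. 48 (1987).
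\bibitem{BM} D. Brydges and Ph. A. Martin, Coulomb systems at low density: a review, J. Stat. Phys. 96 (1999); arXiv:cond-mat/9904122.
\bibitem{BS} D. Brydges and E. Seiler, Absence of screening in certain lattice gauge and plasma models, J. Stat. Phys. 42 (1986).
\bibitem{BY} D. Brydges and H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, Comm. Math. Phys. 129 (1990).
\bibitem{CDL} E. Canc\`es, A. Deleurence and M. Lewin, A new approach to the modeling of local defects in crystals: the reduced Hartree--Fock case, Comm. Math. Phys. 281 (2008).
\bibitem{CE} E. Canc\`es and V. Ehrlacher, Local defects are always neutral in the Thomas--Fermi--von Weizs\"acker theory of crystals, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem{CLT} E. Canc\`es, A. Levitt and J. Thomas, Decay of interatomic force constants in the reduced Hartree--Fock model, arXiv:2506.09595.
\bibitem{CLL} I. Catto, C. Le Bris and P.-L. Lions, \emph{The Mathematical Theory of Thermodynamic Limits: Thomas--Fermi Type Models}, Oxford University Press, 1998.
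\bibitem{CLO} H. Chen, J. Lu and C. Ortner, Thermodynamic limit of crystal defects with finite temperature tight binding, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{CM} F. Cornu and Ph. A. Martin, Electron gas beyond the random-phase approximation: algebraic screening, Phys. Rev. A 44 (1991).
\bibitem{Fef} C. Fefferman, The thermodynamic limit for a crystal, Comm. Math. Phys. 98 (1985).
\bibitem{FP} J. Fr\"ohlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, I, Comm. Math. Phys. 59 (1978); II, J. Stat. Phys. 23 (1980).
\bibitem{GK} K. Gaw\c{e}dzki and A. Kupiainen, Block spin renormalization group for dipole gas and $(\nabla\phi)^4$, Ann. Physics 147 (1983).
\bibitem{Gin} J. Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.
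\bibitem{GLO} D. Gontier, J. Lu and C. Ortner, Thermodynamic limits of electronic systems, arXiv:2309.05118.
\bibitem{HLS} C. Hainzl, M. Lewin and J. P. Solovej, The thermodynamic limit of quantum Coulomb systems. Part II. Applications, Adv. Math. 221 (2009).
\bibitem{Imb} J. Imbrie, Debye screening for jellium and other Coulomb systems, Comm. Math. Phys. 87 (1983).
\bibitem{Levitt} A. Levitt, Screening in the finite-temperature reduced Hartree--Fock model, Arch. Ration. Mech. Anal. 238 (2020).
\bibitem{LL} E. H. Lieb and J. L. Lebowitz, The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei, Adv. Math. 9 (1972).
\bibitem{LN} E. H. Lieb and H. Narnhofer, The thermodynamic limit for jellium, J. Stat. Phys. 12 (1975).
\bibitem{NO} F. Q. Nazar and C. Ortner, Locality of the Thomas--Fermi--von Weizs\"acker equations, Arch. Ration. Mech. Anal. 224 (2017).
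\bibitem{OT} C. Ortner and J. Thomas, Point defects in tight binding models for insulators, arXiv:2004.05356.
\bibitem{Pen} O. Penrose, Convergence of fugacity expansions for classical systems, in \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.
\bibitem{Sim} B. Simon, Schr\"odinger semigroups, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{Thomas} J. Thomas, Locality of interatomic interactions in self-consistent tight binding models, arXiv:2004.09323.
\end{thebibliography}

\end{document}
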